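\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1in]{geometry}
\setlist[enumerate,1]{leftmargin=1cm,label=(\roman*),ref=(\roman*)}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{A conformal diffusion on Brownian continuum random trees}
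\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Aldous diffusion moves the Brownian continuum random tree by carrying mass between distant parts of it. We construct a reversible diffusion with the same stationary tree in which the noise acts locally. The tree is embedded in the plane by conformal welding and deformed by a stochastic Schiffer variation, whose intensity is uniquely determined by the Brownian law. The welding map, the coding excursion and the real tree all have H\"older continuous paths, and conditional expectations of holomorphic observables are explicit. The process is obtained from polynomials whose critical values diffuse independently, with the area theorem supplying a Lyapunov function. As a static application we find an exact multifractal exponent of the welded tree: its average integral means spectrum satisfies $\beta(4)=2$.
\end{abstract}

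\maketitle

\section{Introduction}

Aldous proposed two Markov chains on binary trees. In the first \cite{Al00}, a leaf is removed and reattached to a uniform edge. In the second \cite{Al94}, the tree is dual to a triangulated polygon and a uniform diagonal is flipped. Both stationary laws rescale to the Brownian continuum random tree (BCRT) \cite{Al93}. For the first chain, the diffusion on continuum trees that Aldous asked for was constructed by Forman, Pal, Rizzolo and Winkel \cite{FPRW18,FPRW23}. That process is driven by long-range transport of mass. A flip only rearranges the tree near one edge, and we know of no published diffusion on the BCRT of this local kind. The purpose of this paper is to construct one.

The coordinates that make this possible are conformal. Let $\be$ be a standard Brownian excursion. For $0\le x\le x'\le1$ put $d_\be(x,x')=\be(x)+\be(x')-2\min_{[x,x']}\be$. The quotient $\cT_\be$ of the circle $\bR/\bZ$ by $\{d_\be=0\}$ is the BCRT. Let $\Sigma$ be the set of univalent maps
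\[
\Phi(w)=w+\sum_{k\ge2}a_kw^{1-k},\qquad |w|>1,
\]
and let $K_\Phi$ be the complement of the image of $\Phi$. We call $\Phi\in\Sigma$ the \emph{welding} of $\be$ if it has a H\"older continuous extension to $|w|=1$ with $\Phi(e^{2\pi ix})=\Phi(e^{2\pi ix'})$ exactly when $d_\be(x,x')=0$. Lin and Rohde \cite{LR} proved that the welding a.s.\ exists and is unique. The set $K_\Phi$ is then a copy of $\cT_\be$ in the plane, with harmonic measure as its mass measure.

An infinitesimal regluing of the plane at a point $z\in K_\Phi$ changes $\Phi(w)$ by a multiple of $1/(\Phi(w)-z)$. This is Schiffer's variation, and it is the local move that drives our process. The following theorem collects our results on the dynamics.

\begin{theorem}\label{thm:main}
There is a stationary reversible diffusion $(\Phi_t,t\ge0)$ in $\Sigma$ with the following properties.
\begin{enumerate}
\item\label{m:stat} For each $t$, the map $\Phi_t$ is a.s.\ the welding of a Brownian excursion $\be_t$.
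\item\label{m:cont} The $\be_t$ can be chosen so that $t\mapsto\Phi_t$ and $t\mapsto\be_t$ are a.s.\ locally H\"older continuous in the uniform norms. In particular, $(\cT_{\be_t},t\ge0)$ is continuous in the Gromov--Hausdorff--Prokhorov metric. Almost surely, $K_{\Phi_t}$ is a dendrite for all $t$.
\item\label{m:sde} For $|w|>1$, the processes $M_t(w)=\Phi_t(w)-\Phi_0(w)-\int_0^t(w\Phi_s'(w)-\Phi_s(w))\,ds$ are continuous martingales with $\langle M(w),M(w')\rangle=0$ and
\[
\big\langle M(w),\overline{M(w')}\big\rangle_t=\int_{[0,t]\times\bC}\frac{\nu(ds,dz)}{(\Phi_s(w)-z)\overline{(\Phi_s(w')-z)}} .
\]
Here $\nu$ is a random measure on $\{(s,z)\colon z\in K_{\Phi_s}\}$, whose intensity is the unique noise measure of Definition \ref{def:noise}.
\item\label{m:exact} For every polynomial $f$ in $a_2,a_3,\ldots$ we have $\bE[f(\Phi_t)\mid\Phi_0]=f\big(e^{-t}\Phi_0(e^t\,\cdot\,)\big)$.
\item\label{m:poly} The Dirichlet forms of the polynomial evolutions of Definition \ref{def:poly} converge to that of $(\Phi_t)$ on smooth functions of finitely many coefficients. These evolutions are tight. Each of their limits is stationary and reversible and satisfies \ref{m:stat}, \ref{m:cont} and \ref{m:exact}.
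\end{enumerate}
\end{theorem}

Theorem \ref{thm:diffusion} constructs the process and gives \ref{m:stat}, \ref{m:sde} and \ref{m:exact}. Property \ref{m:cont} is Proposition \ref{prop:cont}, and \ref{m:poly} follows from Theorems \ref{thm:noise} and \ref{thm:tight} together with that proposition.

The balance between noise and drift in \ref{m:sde} also has a purely static consequence.

\begin{theorem}\label{thm:beta}
If $\Phi$ is the welding of a Brownian excursion, then as $\eps\downarrow0$,
\[
\int_{1+\eps}^2(r-1)\,\bE|\Phi'(r)|^4\,dr\asymp\log(1/\eps).
\]
Hence $\beta(4):=\limsup_{r\downarrow1}\log\bE|\Phi'(r)|^4/|\log(r-1)|$ equals $2$, and $\Phi$ is a.s.\ H\"older continuous of every order less than $1/4$.
\end{theorem}

We should be clear about what is not proved. We do not show that the martingale problem in \ref{m:sde} has a unique solution, so we do not identify the full law of the limits in \ref{m:poly} with that of the diffusion. We do not prove ergodicity. We expect that the diffusion is the scaling limit of Aldous's flip chain, but that remains a conjecture and no result below concerns that chain.

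\subsection{Related work of Lin and Rohde, and other tree-valued processes}

The closest earlier work is that of Lin and Rohde \cite{LR}. Besides constructing the welding, they show that it is the limit of uniform random Shabat trees, a model considered by Biane \cite{Bi}. Their results are static. We need quantitative versions for a different family of polynomials, and so we reprove the existence of the welding along the way. Our Appendix \ref{sec:app} follows their idea of surrounding a point by many closed chains of chords. The passage from H\"older bounds to area bounds is an argument of Jones and Makarov \cite{JM}. The description of polynomials by chords is due to Thurston \cite{Thu}. Average integral means spectra are known for SLE \cite{BS}; we know of no earlier nontrivial exact value for the welded BCRT.

The limit of the leaf-moving chain was treated in a topology without distances by L\"ohr, Mytnik and Winter \cite{LMW}, and its mixing time was found by F\'eray and Teyssier \cite{FT}. Curien and Marzouk \cite{CM} obtain a diffusion on the BCRT from R\'emy's growth algorithm. The processes of \cite{EPW,EW} move by regrafting whole subtrees, and they jump. For the flip chain, the recent work \cite{AFST} bounds the mixing time but does not address a continuum limit. Cai \cite{Cai} constructs a reversible diffusion on SLE weldings from a Weil--Petersson gradient.

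\subsection{Structure of the paper}

Section \ref{sec:prelim} collects facts about univalent maps and polynomials. Section \ref{sec:def} defines the polynomial evolutions and states the results in detail. Section \ref{sec:fixed} proves estimates for fixed degree, of which Proposition \ref{prop:lyap} is the key one. Section \ref{sec:static} identifies the limiting welding and its noise measure and proves Theorem \ref{thm:beta}. Section \ref{sec:diff} constructs the diffusion, and Section \ref{sec:cont} proves continuity of the trees. One geometric estimate is deferred to Appendix \ref{sec:app}.

Throughout, constants $c,C$ and those implied by $\lesssim$ and $\asymp$ are positive, may change from line to line, and never depend on the degree $N$.

\section{Preliminaries on univalent maps and polynomials}\label{sec:prelim}

\subsection{Univalent maps}

The classical facts used here are in \cite{Pom}. With the topology of coefficientwise convergence $\Sigma$ is compact, and $K_\Phi\subset\{|z|\le2\}$. We write $w=e^{2\pi(y+ix)}$ and call $y>0$ the \emph{height}. We write $\Phi(x)$ for the boundary value at $x\in\bR/\bZ$, when it exists. Let $F_\eps$ be the complement of $\Phi(\{y>\eps\})$, and set
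\[
A_n=1-\sum_{k=2}^n(k-1)|a_k|^2 .
\]
By the area theorem, $A_n\in[0,1]$ decreases to $|K_\Phi|/\pi$, and $|F_\eps|=\pi r^2\big(1-\sum_k(k-1)|a_k|^2r^{-2k}\big)$ with $r=e^{2\pi\eps}$. Hence, for $\eps\le1$,
\begin{equation}\label{eq:area}
A_n\le|F_\eps|+e^{-4\pi\eps n}\qquad\text{and}\qquad|F_\eps|\lesssim A_n+n\eps .
\end{equation}
At heights at most $1$, Koebe's theorems give
\begin{equation}\label{eq:koebe}
(|w|-1)|\Phi'(w)|\asymp\dist(\Phi(w),K_\Phi)\gtrsim(|w|-1)^2 .
\end{equation}
A \emph{box} is a set $Q=I\times[|I|,2|I|]$ in the coordinates $(x,y)$, where $I$ is a dyadic arc of length at most $1/2$. On a box, $|\Phi'|$ varies by a bounded factor, and so does $|\Phi-z|$ for $z\in K_\Phi$.

\begin{lemma}\label{lem:LA}
Let $z\in K_\Phi$, $\delta>0$, $\rho(\zeta)=(|\zeta-z|+\delta)^{-1}$ and $\Lambda=\log(2+1/\delta)$. Consider a random finite family of vertical or horizontal segments at heights at most $1$, and let $\pi(Q)$ be the expected number of them that meet $Q$. The expected total $\rho$-length of their images under $\Phi$ is $\lesssim(\Lambda\sum_Q\pi(Q)^2)^{1/2}$.
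\end{lemma}

\begin{proof}
The part of a segment in $Q$ contributes $\lesssim(\int_{\Phi(Q)}\rho^2)^{1/2}$. The sets $\Phi(Q)$ have disjoint interiors and lie in a fixed disc, on which $\int\rho^2\lesssim\Lambda$. Apply the Cauchy--Schwarz inequality.
\end{proof}

For $z\in F_\eps$ and $s\in\{3,4\}$ define, with $dA$ denoting area,
\[
W_s(\Phi,z,\eps)=\int_{2\eps<y<1}\left(\frac{(|w|-1)|\Phi'(w)|}{|\Phi(w)-z|}\right)^s\frac{dA(w)}{(|w|-1)^2}.
\]

\begin{lemma}\label{lem:ray}
\begin{enumerate}
\item If $z\in K_\Phi$, then $W_4\lesssim\log(1/\eps)$.
\item For each $\gamma>0$ there is $c>0$ such that, for small $\eps$, if $z\in F_\eps$ and $\dist(z,\partial F_{2\eps})\le\eps^\gamma$, then $W_s\ge c\log(1/\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), \eqref{eq:koebe} and the substitution $\zeta=\Phi(w)$ bound $W_4$ by a multiple of the integral of $|\zeta-z|^{-2}$ over $c\eps^2<|\zeta-z|<C$.

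For (ii), follow the vertical ray from the point of $\partial F_{2\eps}$ nearest to $z$ up to height $1$. It meets $O(\log(1/\eps))$ boxes, and $\log|\Phi-z|$ increases along it by at least $\gamma\log(1/\eps)$. The ratio in the integrand varies by a bounded factor on each of these boxes, by Koebe's theorem in $\{y>\eps\}$. So its values on them sum to $\gtrsim\gamma\log(1/\eps)$. H\"older's inequality gives the claim.
\end{proof}

\subsection{Polynomials and trees}\label{sec:polytrees}

All polynomials are of the form $p(z)=z^N+O(z^{N-2})$. Given distinct $v_1,\ldots,v_{N-1}$, exactly $N^{N-2}$ of them have these critical values. They form a holomorphic covering of the space of distinct values. When one value circles once around a single other value, the monodromy is the square of a Hurwitz move on two transpositions, so it has order $1$ or $3$. See \cite[Chapter 5]{LZ}. We write $c_e$ for the critical point with value $v_e$, and $\partial_e=\partial/\partial v_e$.

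Suppose that all $|v_e|<1$. Then $p(\Phi_p(w))=w^N$ defines a map $\Phi_p\in\Sigma$, with $K_{\Phi_p}=\{|p|\le1\}$. Its coefficients are polynomials in those of $p$.

Suppose also that the $v_e$ are nonzero and have distinct arguments. For each $e$, cut along the two preimages of the ray $\{sv_e\colon s\ge1\}$ that start at $c_e$. This leaves $N$ sheets, each a copy of the plane with radial slits. The sheets are glued along a tree with edges labeled by $e$, rooted at the sheet that contains $\Phi_p(1)$. For given critical values, this is a bijection between polynomials and rooted edge-labeled trees \cite[Section 3]{Thu}, \cite[Chapter 5]{LZ}. The intersection of a closed sheet with $K_{\Phi_p}$ is a \emph{face}. Its boundary on $\{|p|=1\}$ is parametrized by $\arg p$, and the edge $e$ is attached at the angle $\arg v_e$.

Let $\bP_N$ be the law under which the $v_e$ are independent and uniform in the unit disc and $p$ is uniform given them. Under $\bP_N$ the tree is uniform and independent of the $v_e$, and the law of $\Phi_p$ is invariant under $\Phi\mapsto e^{-i\theta}\Phi(e^{i\theta}\,\cdot\,)$.

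Traverse the curve $\{|p|=1\}$ by $t\mapsto\Phi_p(t/N)$, $0\le t\le N$. Each face is visited for a total time of $1$. Let $s_F$ be the time at which a non-root face $F$ is first entered, and put
\begin{equation}\label{eq:walk}
X(t)=1+\#\{F\colon s_F\le t\}-t .
\end{equation}
This is the time still to be spent in the faces entered so far. Faces are completed in last-in-first-out order, so $X\in[b_F,b_F+1]$ during visits to $F$, where $b_F=X(s_F-)$. Modulo $1$, the time $s_F$ is $\arg v_e/2\pi$ for the parent edge $e$ of $F$. Thus the entrance times are uniformly distributed subject to $X>0$ on $[0,N)$. Equivalently, $X$ is a unit Poisson process minus $t$, started from $1$ and conditioned to hit $0$ for the first time at time $N$. By the cycle lemma and the theorems of Donsker and Vervaat \cite{Ver}, $N^{-1/2}X(N\,\cdot\,)$ converges in law to $\be$.

\section{Definitions of polynomial evolutions and statements of main results}\label{sec:def}

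\subsection{Polynomial evolutions}

Let $Z$ be a complex Brownian motion with $\bE|Z_t|^2=t$, and consider
\begin{equation}\label{eq:V}
dV_t=-V_t\,dt+\sqrt{2(1-|V_t|^2)}\,dZ_t .
\end{equation}
This diffusion is reversible for the uniform law on the disc. The process $|V|^2$ is a Wright--Fisher diffusion that does not reach $1$. Independent copies of $V$ a.s.\ never collide, because they are locally elliptic in the plane.

\begin{definition}\label{def:poly}
Start from $p_0\sim\bP_N$. Let the critical values follow independent copies of \eqref{eq:V}, and let $p_t$ be the continuous lift of their motion. The \emph{polynomial evolution} of degree $N$ is $\Phi^N_t=\Phi_{p_{Nt}}$, $t\ge0$.
\end{definition}

Lifting a path is a bijection between fibers, so this process is stationary and reversible. Its stationary law satisfies the following estimate, proved in Appendix \ref{sec:app}. Let $S(x,\eps)$ be the union of $\Phi_p([x,x+\eps]\times[0,\eps])$ and of all faces that meet $\Phi_p([x,x+\eps]\times\{0\})$.

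\begin{proposition}\label{prop:holder}
For every $A>0$ there are $c,C$ such that, for all $N$, $x$ and $\eps\in[1/N,1]$,
\[
\bP_N\big(\diam S(x,\eps)>C\eps^c\big)\le C\eps^A .
\]
\end{proposition}

\begin{theorem}\label{thm:weld}
Almost surely $\be$ has a unique welding. Under $\bP_N$, the map $\Phi_p$ converges in distribution to this welding, in the uniform norm.
\end{theorem}

The first assertion is that of \cite{LR}. We write $\bP$ for the law of the welding.

\subsection{The noise measure}

Give $a_k$ the \emph{weight} $k$. A polynomial $f$ in the $a_k$ that is homogeneous of weight $k$ satisfies $f(r^{-1}\Phi(r\,\cdot\,))=r^{-k}f(\Phi)$. Let $\cC$ be the algebra of smooth real functions of finitely many $a_k$. Define polynomials $q_k$ in $z$ and the coefficients, and a derivation $D$, by
\[
\frac1{\Phi(w)-z}=\sum_{k\ge2}q_k(\Phi,z)w^{1-k},\qquad D\varphi(\Phi,z)=\sum_kq_k(\Phi,z)\frac{\partial\varphi}{\partial a_k}(\Phi).
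\]
Here $\partial/\partial a_k$ is the Wirtinger derivative, and $q_2=1$. By \eqref{eq:koebe}, for each $r>1$ we have $|q_k|\le C_rr^k$ whenever $z\in K_\Phi$.

\begin{definition}\label{def:noise}
A \emph{noise measure} is a finite measure $\mu$ on the compact set $\{(\Phi,z)\colon\Phi\in\Sigma,\ z\in K_\Phi\}$ such that
\begin{enumerate}[label=(N\arabic*),ref=(N\arabic*),leftmargin=1.2cm]
\item\label{N1} $\int Df\,\overline{Dg}\,d\mu=(k+l)\,\bE[f\bar g]$ for all homogeneous polynomials $f,g$ of weights $k,l$, where the expectation is under $\bP$;
\item\label{N2} $\int A_n\,d\mu=O(n^{-c})$ for some $c>0$.
\end{enumerate}
\end{definition}

The finite-degree counterparts are
\[
\nu_p=2N\sum_e\frac{1-|v_e|^2}{|p''(c_e)|^2}\,\delta_{c_e},\qquad\mu_N=\bE_N[\delta_{\Phi_p}\otimes\nu_p].
\]
We will see that the Dirichlet form of $\Phi^N$ on $\cC$ is $\cE_N(\varphi)=\int|D\varphi|^2d\mu_N$.

\begin{theorem}\label{thm:noise}
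There is exactly one noise measure $\mu$, and $\mu_N\to\mu$ weakly. In particular, $\cE_N(\varphi)\to\cE(\varphi):=\int|D\varphi|^2d\mu$ for every $\varphi\in\cC$.
\end{theorem}

\subsection{The diffusion}

We will use the following moment condition: for some $\theta,C>0$,
\begin{equation}\label{eq:mom}
\bE|a_k(\Phi_\delta)-a_k(\Phi_0)|^4\le Ck^4\delta^{1+\theta}\qquad\text{for all }k\ge2,\ \delta\le1 .
\end{equation}

\begin{theorem}\label{thm:tight}
The processes $\Phi^N$ are tight in $C([0,\infty),\Sigma)$. Every limit $(\Phi_t)$ is stationary and reversible with marginal $\bP$, satisfies \eqref{eq:mom}, and makes $e^{kt}f(\Phi_t)$ a martingale for every homogeneous $f$ of weight $k$. Moreover, for $\varphi\in\cC$,
\begin{equation}\label{eq:sup}
\cE(\varphi)=\lim_{\delta\downarrow0}\cE^\delta(\varphi)=\sup_{\delta>0}\cE^\delta(\varphi),\qquad\text{where }\ \cE^\delta(\varphi)=\frac1{2\delta}\bE\big(\varphi(\Phi_\delta)-\varphi(\Phi_0)\big)^2 .
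\end{equation}
\end{theorem}

\begin{theorem}\label{thm:diffusion}
The form $(\cE,\cC)$ is closable in $L^2(\bP)$. Its closure is a regular, strongly local, conservative Dirichlet form on the support of $\bP$. The associated diffusion, started from $\bP$, satisfies \eqref{eq:mom} and Theorem \ref{thm:main}\ref{m:stat}, \ref{m:sde} and \ref{m:exact}.
\end{theorem}

\begin{proposition}\label{prop:cont}
Every continuous stationary process in $\Sigma$ with marginal $\bP$ that satisfies \eqref{eq:mom} also satisfies Theorem \ref{thm:main}\ref{m:cont}.
\end{proposition}

\section{Proofs of results for fixed $N$}\label{sec:fixed}

\subsection{The generator}

The variation of $p$ that moves only $v_e$, at unit speed, is the Lagrange polynomial $p'(z)/(p''(c_e)(z-c_e))$. Differentiating $p(\Phi_p(w))=w^N$ therefore gives
\[
\partial_e\Phi_p(w)=-\frac{1}{p''(c_e)(\Phi_p(w)-c_e)},\qquad\text{that is,}\qquad\partial_e\varphi=-\frac{D\varphi(\Phi_p,c_e)}{p''(c_e)} .
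\]
Replacing $p(z)$ by $s^Np(z/s)$ multiplies each $v_e$ by $s^N$ and $a_k$ by $s^k$. Hence $N\sum_ev_e\partial_ea_k=ka_k$. The generator of the sped-up process is $L=N\sum_e\big(2(1-|v_e|^2)\partial_e\bar\partial_e-v_e\partial_e-\bar v_e\bar\partial_e\big)$. On $\cC$ it becomes
\begin{equation}\label{eq:L}
L\varphi=\sum_{k,l}\frac{\partial^2\varphi}{\partial a_k\partial\bar a_l}\int q_k\bar q_l\,d\nu_p-\sum_kk\Big(a_k\frac{\partial\varphi}{\partial a_k}+\bar a_k\frac{\partial\varphi}{\partial\bar a_k}\Big).
\end{equation}
In particular, for homogeneous $f,g$ of weights $k,l$,
\begin{equation}\label{eq:Lfg}
Lf=-kf,\qquad L(f\bar g)=\int Df\,\overline{Dg}\,d\nu_p-(k+l)f\bar g .
\end{equation}
Put $\Gamma_k=\int|q_k|^2d\nu_p=2N\sum_e(1-|v_e|^2)|\partial_ea_k|^2$.

\begin{lemma}\label{lem:crude}
For $2\le k\le N$ we have $\|\Gamma_k\|_{L^{5/4}(\bP_N)}\lesssim N^4$.
\end{lemma}

\begin{proof}
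Fix all critical values but $v_e$, and continue $a_k$ analytically in $v_e$ over $\{|v|<3\}$. There $\Phi_p$ is univalent on $|w|>3^{1/N}$, so $|a_k|\le3^{k/N}\le3$. Let $v'$ be the fixed value nearest to $v_e$, and $g=|v_e-v'|$. Let $g'$ be the minimum of $1$ and the distance from $v'$ to the other fixed values.

If $g<g'/2$, use that on $|v-v'|<g'$ the coefficient $a_k$ is a bounded holomorphic function of $(v-v')^{1/3}$. Cauchy's estimate gives $|\partial_ea_k|\lesssim g^{-2/3}g'^{-1/3}$. If $g\ge g'/2$, it gives $|\partial_ea_k|\lesssim1+1/g\lesssim1+g^{-2/3}g'^{-1/3}$. So $\Gamma_k/N$ is bounded by a constant times a sum of $O(N^3)$ terms of the form $1+|v_e-v_{e'}|^{-4/3}(1+|v_{e'}-v_{e''}|^{-2/3})$, with distinct indices. Each has bounded norm in $L^{5/4}$.
\end{proof}

Since $q_k$ is bounded and $q_2=1$, it follows that $L\varphi$ is integrable for every $\varphi\in\cC$. It\^o's formula shows that $\varphi(\Phi^N_t)-\int_0^tL\varphi\,ds$ is a square-integrable martingale. By stationarity and reversibility,
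\[
\bE_N[L\varphi]=0,\qquad\bE_N[\psi L\varphi]=\bE_N[\varphi L\psi],\qquad-\bE_N[\varphi L\varphi]=\cE_N(\varphi).
\]
From \eqref{eq:Lfg} and the area theorem, $\bE_N\Gamma_k=2k\,\bE_N|a_k|^2\le4$.

\subsection{The area as a Lyapunov function}

The bound $\bE_N\Gamma_k\le4$ does not rule out that all the noise is produced in rare bursts, which would become jumps in the limit. We exclude this by showing that little noise is produced while the area is large.

\begin{corollary}\label{cor:area}
For every $A>0$ there are $c,C$ such that $\bP_N(A_n>Cn^{-c})\le Cn^{-A}$ for $2\le n\le N$.
\end{corollary}

\begin{proof}
Take $\eps=n^{-1/2}$, which we may assume small. The set $F_{2\eps}$ is covered by $O(1/\eps)$ sets $S(x,2\eps)$, each of which meets $\partial F_{2\eps}$. By Proposition \ref{prop:holder}, outside an event of probability $O(n^{-A})$ they all have diameter at most $\eps^\gamma$, for some $\gamma>0$. Lemma \ref{lem:ray} then gives $W_3(\Phi_p,z,\eps)\ge c\log(1/\eps)$ for all $z\in F_\eps$.

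By Koebe's theorem, $W_3$ is at most a constant times the Marcinkiewicz integral
\[
J(z)=\int_{\mathbb D}\frac{\dist(\zeta,F_\eps)}{|\zeta-z|^3}\,dA(\zeta),
\]
where $\mathbb D$ is a fixed large disc. For any closed subset $F$ of a disc, the corresponding integral satisfies $\int_Fe^{c_0J}dA\le C|\mathbb D|$, with absolute constants \cite{Zyg}. Hence $|F_\eps|\lesssim\eps^{c'}$, and \eqref{eq:area} concludes.
\end{proof}

\begin{proposition}\label{prop:lyap}
There are $c,C$ such that $\bE_N[A_n\Gamma_k]\le Cn^{-c}$ for all $2\le k\le n\le N$.
\end{proposition}

\begin{proof}
Put $G_n=\sum_{k\le n}(k-1)\Gamma_k$. By \eqref{eq:Lfg} and the area theorem,
\begin{equation}\label{eq:LA}
-G_n\le LA_n\le-G_n+2n .
\end{equation}
By Corollary \ref{cor:area} we can fix an integer $m\ge2$ with $\bE_NA_n^m\lesssim n^{-70}$ for all $n\le N$. Let $u(n)=\bE_N[A_n^mG_n]$. If $\sqrt N<n\le N$, then Lemma \ref{lem:crude} and H\"older's inequality give $u(n)\lesssim N^6n^{-14}\le n^{-2}$.

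Now let $n'=n^2\le N$. Convexity and \eqref{eq:LA} give $-L(A_n^m)\le mA_n^{m-1}G_n$. Using $G_n\le G_{n'}\le2n'-LA_{n'}$ and then the symmetry of $L$, we get
\[
u(n)\le2n'\,\bE_NA_n^m-\bE_N[A_{n'}L(A_n^m)]\le2n'\,\bE_NA_n^m+m\,\bE_N[A_{n'}A_n^{m-1}G_n].
\]
By Young's inequality, $mA_{n'}A_n^{m-1}\le\frac12A_n^m+C_mA_{n'}^m$. Therefore
\[
u(n)\le Cn^{-2}+2C_m\,u(n^2).
\]
Iterate until the argument exceeds $\sqrt N$. This gives $u(n)\lesssim\sum_{i\ge0}(2C_m)^in^{-2^{i+1}}\lesssim n^{-2}$. Finally, $\bE_N[A_n\Gamma_k]\le u(n)^{1/m}(\bE_N\Gamma_k)^{1-1/m}\lesssim n^{-2/m}$.
\end{proof}

\begin{lemma}\label{lem:kac}
Let $B^k_t=\int_0^t\Gamma_k(p_{Ns})\,ds$. There are $\theta,C>0$ such that, for $N^{-2}\le\delta\le1$, the process $\Phi^N$ satisfies \eqref{eq:mom}, and $\bE(B^k_\delta)^2\le C\delta^{1+\theta}$ whenever $k\le\delta^{-1/2}$.
\end{lemma}

\begin{proof}
For $k>\delta^{-1/2}$, the bound \eqref{eq:mom} with $\theta\le1$ follows from $|a_k|\le1$. Otherwise put $n=\lfloor\delta^{-1/2}\rfloor\in[k,N]$. Since $A_n\ge0$, the upper bound in \eqref{eq:LA} shows that at every stopping time $s\le\delta$,
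\[
\bE[B^k_\delta-B^k_s\mid\cF_s]\le A_n(\Phi^N_s)+2n\delta .
\]
Hence, by Proposition \ref{prop:lyap},
\begin{equation}\label{eq:kac}
\bE(B^k_\delta)^2=2\,\bE\int_0^\delta(B^k_\delta-B^k_s)\,dB^k_s\le2\delta\int(A_n+2n\delta)|q_k|^2d\mu_N\lesssim\delta(n^{-c}+n\delta).
\end{equation}
The process $a_k(\Phi^N_t)$ has drift $-ka_k$, and its martingale part has bracket $B^k$ with its conjugate. The Burkholder--Davis--Gundy inequality gives \eqref{eq:mom}.
\end{proof}

\section{The Brownian welding and its noise measure}\label{sec:static}

\subsection{Identification of the stationary law}

Let $H(\be)$ be the H\"older constant of exponent $1/3$ of $\be$ on the circle. It has moments of all orders. The next lemma is deterministic.

\begin{lemma}\label{lem:inverse}
Suppose that $\Phi\in\Sigma$ extends continuously to the circle and that $\Phi(x)=\Phi(x')$ whenever $d_\be(x,x')=0$. Then for all $x,x'$, with absolute constants,
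\[
d_\be(x,x')\le CH(\be)\,|\Phi(x)-\Phi(x')|^c .
\]
\end{lemma}

\begin{proof}
Let $\ell=d_\be(x,x')>0$ and take any $\delta>|\Phi(x)-\Phi(x')|$. Since $\ell\le2H(\be)$, we may assume that $\delta$ is small. Choose a uniform point on the path from $x$ to $x'$ in $\cT_\be$. It has two preimages on the circle that separate $x$ from $x'$. The images of the vertical rays above them land at a common point and form a Jordan curve through $\infty$. The images of the two sectors between the rays lie on opposite sides of this curve. So the curve meets the straight segment from $\Phi(x)$ to $\Phi(x')$.

Apply Lemma \ref{lem:LA} to these two rays up to height $1$, with $z=\Phi(x)$. One of them comes within $\delta$ of $z$, so their total $\rho$-length is at least $\log(1/2\delta)$. An arc $I$ has image of diameter $\lesssim H(\be)|I|^{1/3}$ in $\cT_\be$. Thus a box over $I$ has $\pi(Q)\lesssim\min\{1,H(\be)|I|^{1/3}/\ell\}$, while $\pi$ has bounded sum over the boxes of each size. It follows that $\sum_Q\pi(Q)^2\lesssim\log(2+H(\be)/\ell)$. Lemma \ref{lem:LA} now gives $\log(1/\delta)\lesssim\log(2+H(\be)/\ell)$, which is the claim.
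\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weld}]
Apply Proposition \ref{prop:holder} with $A=3$ and take a union bound over dyadic scales and arcs. This shows that $\Phi_p$ is tight in the uniform norm, that every limit is H\"older continuous, and that the largest diameter of a face tends to $0$ in probability. Let $(\Phi,\be)$ be a subsequential limit of $(\Phi_p,N^{-1/2}X(N\,\cdot\,))$, realized a.s.

Suppose $\be(x)=\be(x')$ and $\be>\be(x)$ on $(x,x')$. Fix a time in $(x,x')$ and a level slightly above $\be(x)$. The jump of $X$ that last crosses the corresponding level before that time, and the next return of $X$ to that level, occur on the same face. Letting $N\to\infty$ and then lowering the level gives $\Phi(x)=\Phi(x')$. The local minima of $\be$ are distinct, so such pairs generate the relation $\{d_\be=0\}$. By Lemma \ref{lem:inverse}, $\Phi$ makes no other identifications. Hence $\Phi$ is a welding of $\be$. The image of the circle is a dendrite, which does not separate the plane and so equals $K_\Phi$.

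If $\widetilde\Phi$ is another welding of $\be$, then $\widetilde\Phi\circ\Phi^{-1}$ extends to a homeomorphism of the plane that is conformal off $K_\Phi$. Boundaries of H\"older domains are conformally removable \cite{JSm}, so this map is the identity. The limit is therefore unique.
\end{proof}

Proposition \ref{prop:holder}, for the images of the squares $[x,x+\eps]\times[0,\eps]$, and Corollary \ref{cor:area} pass to the limit. We use them under $\bP$ at all scales.

\subsection{Uniqueness of the noise measure}

\begin{proof}[Proof of Theorem \ref{thm:noise}]
The measures $\mu_N$ have mass $\bE_N\Gamma_2\le4$. Any subsequential limit satisfies \ref{N1}, by \eqref{eq:Lfg} and Theorem \ref{thm:weld}. It satisfies \ref{N2} by Proposition \ref{prop:lyap} with $k=2$. It remains to show that any two noise measures $\mu,\mu'$ agree.

By \ref{N2} and the Borel--Cantelli lemma, $A_n$ decays polynomially for $(\mu+\mu')$-a.e.\ $\Phi$. By \eqref{eq:area}, so does $|F_{2\eps}|$. The distance from $z\in K_\Phi$ to $\partial F_{2\eps}$ is at most $|F_{2\eps}|^{1/2}$. Lemma \ref{lem:ray} therefore gives
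\begin{equation}\label{eq:W}
W_4\lesssim\log(1/\eps)\ \text{ everywhere},\qquad\liminf_{\eps\downarrow0}\frac{W_4}{\log(1/\eps)}>0\ \text{ a.e.}
\end{equation}

Fix monomials $f_0,g_0$ in the $a_k$ and integers $i,j\ge0$. For $|w|>1$ consider
\[
f=f_0\,\Phi(w)^i\,\Phi'(w)^2,\qquad g=g_0\,\Phi(w)^j\,\Phi'(w)^2 .
\]
These are geometrically convergent series of homogeneous polynomials, so \ref{N1} gives $\int Df\,\overline{Dg}\,d(\mu-\mu')=0$. We have $D(\Phi(w))=(\Phi(w)-z)^{-1}$ and $D(\Phi'(w))=-\Phi'(w)(\Phi(w)-z)^{-2}$. Hence, uniformly at heights at most $1$,
\[
Df\,\overline{Dg}=4f_0\bar g_0z^i\bar z^j\frac{|\Phi'(w)|^4}{|\Phi(w)-z|^4}+O\left(\frac{|\Phi'(w)|^4}{|\Phi(w)-z|^3}\right).
\]
Integrate against $(|w|-1)^2dA(w)$ over $2\eps<y<1$. By \eqref{eq:koebe}, the error term contributes $\lesssim\int_{|\zeta|<C}|\zeta-z|^{-1}dA(\zeta)\lesssim1$. Thus
\[
\int f_0\bar g_0z^i\bar z^j\,W_4(\Phi,z,\eps)\,d(\mu-\mu')=O(1)\qquad\text{as }\eps\downarrow0 .
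\]
Let $W$ be a weak-$*$ limit point of $W_4/\log(1/\eps)$ in $L^\infty(\mu+\mu')$. The Stone--Weierstrass theorem gives $W\cdot(\mu-\mu')=0$. By \eqref{eq:W} and Fatou's lemma, $W>0$ a.e. So $\mu=\mu'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:beta}]
Write $\Phi'(w)^2=\sum_kb_kw^{-k}$, where $b_k$ is homogeneous of weight $k$. By rotation invariance, $m(r):=\bE|\Phi'(r)|^4=\sum_k\bE|b_k|^2r^{-2k}$, which is decreasing in $r$. Taking $f=g=\Phi'(w)^2$ in \ref{N1} yields
\[
4\int\frac{|\Phi'(w)|^4}{|\Phi(w)-z|^4}\,d\mu=-r\,m'(r),\qquad r=|w| .
\]
The measure $\mu$ is not zero: otherwise \ref{N1} would force all $a_k=0$ a.s., whereas $A_n\to0$. So \eqref{eq:W} and Fatou's lemma give $\int W_4\,d\mu\asymp\log(1/\eps)$. By the last display, $\int_{1+\eps}^2(r-1)^2|m'(r)|\,dr\asymp\log(1/\eps)$. Integrating by parts,
\[
\eps^2m(1+\eps)+2\int_{1+\eps}^2(r-1)m(r)\,dr\asymp\log(1/\eps).
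\]
The first term is $\lesssim\int_{1+\eps/2}^{1+\eps}(r-1)m(r)\,dr$ by monotonicity, so the stated estimate follows.

We also get $m(1+\eps)\lesssim\eps^{-2}\log(1/\eps)$, so $\beta(4)\le2$. If $\beta(4)<2$, the integral would stay bounded. Finally, the probability that some box of size $\eps$ has an image of diameter greater than $\eps^\alpha$ is $\lesssim\eps^{1-4\alpha}\log(1/\eps)$. For $\alpha<1/4$ this is summable over dyadic $\eps$, which gives the H\"older continuity.
\end{proof}

\section{Construction of the diffusion}\label{sec:diff}

\begin{proof}[Proof of Theorem \ref{thm:tight}]
Fix $k$ and a small $\delta$. For large $N$, Lemma \ref{lem:kac} bounds by $C\delta^\theta/\eta^2$ the probability that $B^k$ increases by more than $\eta$ on one of the intervals $[i\delta,(i+1)\delta]\subset[0,1]$. As $B^k$ is increasing and has stationary increments, it is tight in the space of continuous paths. Continuous martingales with tight brackets are tight \cite[Theorem VI.4.13]{JSh}. The drift of $a_k(\Phi^N)$ is bounded, and $\Sigma$ is compact, so $\Phi^N$ is tight. Stationarity, reversibility, \eqref{eq:mom} and the martingale property of $e^{kt}f(\Phi_t)$ all pass to the limit. The marginal is $\bP$ by Theorem \ref{thm:weld}.

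Let $\cE_N^\delta$ be defined from $\Phi^N$ as in \eqref{eq:sup}. The spectral theorem gives $\cE^\delta_N(\varphi)\le\cE_N(\varphi)$. The increment $\varphi(\Phi^N_\delta)-\varphi(\Phi^N_0)$ is the sum of a martingale increment of variance $2\delta\cE_N(\varphi)$ and of $\int_0^\delta L\varphi\,ds$. By \eqref{eq:L} we have $|L\varphi|\le C_\varphi(1+\Gamma_2)$. So by Lemma \ref{lem:kac} this integral has second moment $O(\delta^{1+\theta})$, for $\delta\ge N^{-2}$. Hence
\[
\cE_N(\varphi)-C_\varphi\delta^{\theta/2}\le\cE^\delta_N(\varphi)\le\cE_N(\varphi).
\]
Letting $N\to\infty$ and using Theorem \ref{thm:noise} proves \eqref{eq:sup}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diffusion}]
Fix a limit process as in Theorem \ref{thm:tight}. Each $\cE^\delta$ is a continuous quadratic form on $L^2(\bP)$. By \eqref{eq:sup}, $\cE(\varphi)$ depends only on the class of $\varphi$ in $L^2(\bP)$, and $\cE$ is lower semicontinuous. It is therefore closable.

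Let $\Sigma_0$ be the support of $\bP$. If $\chi\in\cC$ vanishes on $\Sigma_0$, then $\cE(\chi)=\cE(\chi\operatorname{Re}a_2)=0$. Since $Da_2=1$, this gives $\int\chi^2d\mu=0$. Thus $\mu$ is carried by $\{\Phi\in\Sigma_0\}$.

The algebra $\cC$ is dense in $C(\Sigma_0)$, is closed under smooth compositions, and contains cutoff functions. The form is Markovian by the chain rule, and $\cE(1)=0$. If $\varphi,\psi\in\cC$ have disjoint supports in $\Sigma_0$, then \eqref{eq:mom} gives $\cE^\delta(\varphi,\psi)=O(\delta^\theta)$, so $\cE(\varphi,\psi)=0$. By \cite[Theorems 3.1.1, 3.1.2, 7.2.1 and 7.2.2]{FOT}, the closure is a regular, strongly local, conservative Dirichlet form, and it has an associated diffusion. From now on $(\Phi_t)$ denotes this diffusion started from $\bP$. It satisfies Theorem \ref{thm:main}\ref{m:stat}.

Let $f$ be homogeneous of weight $k$, and extend the forms bilinearly to complex functions. By \eqref{eq:Lfg}, $\cE_N(f,\varphi)=k\,\bE_N[f\varphi]$ for $\varphi\in\cC$. In the limit $\cE(f,\varphi)=k\,\bE[f\varphi]$, and this extends to the closure. So $f$ is an eigenfunction with eigenvalue $-k$, which proves Theorem \ref{thm:main}\ref{m:exact}. In particular,
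\[
M^k_t=a_k(\Phi_t)-a_k(\Phi_0)+k\int_0^ta_k(\Phi_s)\,ds
\]
is a continuous martingale.

By the Leibniz rule, the energy measure of $\varphi\in\cC$ is the $\Phi$-marginal of $2|D\varphi|^2\mu$. This is the Revuz measure of the bracket of the martingale part of $\varphi(\Phi_t)$ \cite[Theorem 5.2.3]{FOT}. Let $\kappa(\Phi,dz)$ be the conditional law of $z$ given $\Phi$ under $\mu$, and put $\nu(ds,dz)=\kappa(\Phi_s,dz)\,d\langle M^2,\overline{M^2}\rangle_s$. Since $q_2=1$, for bounded measurable $h$ we have
\[
\bE\int_{[0,t]\times\bC}h(\Phi_s,z)\,\nu(ds,dz)=t\int h\,d\mu .
\]
This is the sense in which $\mu$ is the intensity of $\nu$. Polarization gives $\langle M^k,M^l\rangle=0$ and $\langle M^k,\overline{M^l}\rangle_t=\int_{[0,t]\times\bC}q_k\bar q_l\,d\nu$. Summing over $k$ and $l$ proves Theorem \ref{thm:main}\ref{m:sde}.

Finally, the proof of Lemma \ref{lem:kac} applies with $B^k=\langle M^k,\overline{M^k}\rangle$. Indeed, It\^o's formula for $A_n(\Phi_t)$ gives the same conditional bound. The estimates $\int|q_k|^2d\mu\le4$ and $\int A_n|q_k|^2d\mu\le Cn^{-c}$, for $k\le n$, needed in \eqref{eq:kac} follow from $\mu_N\to\mu$. This proves \eqref{eq:mom}.
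\end{proof}

\section{Continuity of the trees}\label{sec:cont}

The welding records only which points of the circle are glued. To control distances we must recover $\be$ from these gluings in a stable way. For $\eta>0$, $h\ge0$ and $x\in[\eta,1-\eta]$, let $n_\be(x,h)$ be the largest size of an $\eta$-separated subset of
\[
Z_\be(x,h)=\Big\{s\in[x,1-\eta]\colon\be(s)-\min_{[x,s]}\be\le h\Big\}.
\]

\begin{lemma}\label{lem:count}
For every $A$, outside an event of probability $O(\eta^A)$,
\[
\big|\be(x)-\sqrt{2\eta/\pi}\;n_\be(x,h)\big|\le\eta^{1/5}\qquad\text{for all }x\in\eta\bZ\cap[\eta,1-\eta]\text{ and }h\in\{0,\eta^2\}.
\]
\end{lemma}

\begin{proof}
Fix $x$ and $h$. The increments of $\be$ on $[x,1-\eta]$ have density $O(\eta^{-3/2})$ with respect to Wiener measure, by the explicit transition densities of the excursion. We may therefore treat them as Brownian when discarding events of superpolynomially small probability.

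Put $\tau_0=x$. Let $\tau_{i+1}$ be the first time from $\tau_i+\eta$ onwards at which the path is within $h$ of its running minimum. Then $n=n_\be(x,h)$ is the number of $\tau_i\le1-\eta$. The running minimum does not move on $[\tau_i+\eta,\tau_{i+1}]$. So it decreases on $[\tau_i,\tau_{i+1}]$ by an amount within $h$ of $\sqrt\eta\,|\xi_i|$, where the $\xi_i$ are independent standard normal variables.

Outside a negligible event, $\big|\sum_{i<j}|\xi_i|-j\sqrt{2/\pi}\big|\le\eta^{-1/100}\sqrt j$ for all $j\le1+1/\eta$, and the total descent $\be(x)-\min_{[x,1-\eta]}\be$ is at most $\eta^{-1/100}$. This descent lies between the sums of the first $n-1$ and the first $n$ decrements. It follows that $n\lesssim\eta^{-51/100}$, and then that the descent is within $O(\eta^{0.23})$ of $n\sqrt{2\eta/\pi}$. Finally, $\be(1-\eta)\le\eta^{1/4}$ outside a negligible event.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cont}]
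The set $Z_\be(x,0)$ is determined by the relation $\{d_\be=0\}$: it consists of those $s\in[x,1-\eta]$ that are glued to a point of $[0,x]$. By Lemma \ref{lem:count}, $\be$ is a.s.\ a function of its welding. This defines $\be_t$ for each fixed $t$. We claim that for some $\gamma>0$,
\begin{equation}\label{eq:incr}
\bP\big(\|\Phi_\delta-\Phi_0\|_\infty+\|\be_\delta-\be_0\|_\infty>\delta^\gamma\big)\lesssim\delta^{1+\theta/2}.
\end{equation}

Put $\alpha=\theta/100$. By \eqref{eq:mom}, outside an event of probability $O(\delta^{1+\theta-13\alpha})$, every $a_k$ with $k\le\delta^{-\alpha}$ changes by at most $\delta^{2\alpha}$. Then $|\Phi_\delta-\Phi_0|\lesssim\delta^\alpha$ at all heights at least $\delta^{\alpha/2}$. Apply Proposition \ref{prop:holder} to both maps at the scale $\delta^{\alpha/2}$, with $A$ large. Outside a further event of probability $O(\delta^2)$, we obtain $\|\Phi_\delta-\Phi_0\|_\infty\le\delta^{\gamma_1}$ for some $\gamma_1>0$.

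Now apply Lemma \ref{lem:inverse} and the moment bounds for $H$. There is $\gamma_2>0$ such that, with $\eta=\delta^{\gamma_2}$ and outside another event of probability $O(\delta^2)$,
\[
d_{\be_0}(r,s)=0\quad\Longrightarrow\quad d_{\be_\delta}(r,s)\le\eta^2,
\]
and likewise with the two times exchanged. If $s\in Z_{\be_0}(x,0)$, then $d_{\be_0}(r,s)=0$ for some $r\le x$. Hence $\be_\delta(s)-\min_{[x,s]}\be_\delta\le d_{\be_\delta}(r,s)\le\eta^2$. Thus $Z_{\be_0}(x,0)\subset Z_{\be_\delta}(x,\eta^2)$.

Lemma \ref{lem:count}, with $A$ large, now gives $\be_0(x)\le\be_\delta(x)+2\eta^{1/5}$ on the grid. The reverse inequality holds by symmetry. The H\"older continuity of both excursions extends the bound to all $x$, with a larger constant. This proves \eqref{eq:incr}.

The Borel--Cantelli lemma and dyadic chaining turn \eqref{eq:incr} into a locally H\"older continuous modification of $(\Phi_t,\be_t)$. Its first component is indistinguishable from the given process, since both are continuous in $\Sigma$. The Gromov--Hausdorff--Prokhorov distance between two coded trees is at most a constant times the uniform distance between their excursions \cite{ADH}. So the trees are continuous.

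Finally, $|A_n(\Phi_t)-A_n(\Phi_s)|\lesssim n^2\|\Phi_t-\Phi_s\|_\infty$. Take a time grid of mesh $n^{-C}$, with $C$ large, and apply Corollary \ref{cor:area} at its points with $A=C+2$. This shows that $A_n(\Phi_t)\to0$ a.s., locally uniformly in $t$. So at all times $K_{\Phi_t}$ has zero area, and $\Phi_t$ is continuous up to the circle. Then $K_{\Phi_t}$ is a locally connected continuum with empty interior and connected complement, which is a dendrite.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:holder}}\label{sec:app}

By rotation invariance we take $x=0$, and by adjusting $C$ we may assume that $\eps$ is small, so that $N$ is large. In this appendix the coordinates $(x,y)$ are multiplied by $N$, to match the walk \eqref{eq:walk}. Put
\[
R_j=2^j\eps^{1/3}\sqrt N\quad(j\ge0),\qquad R_{-1}=0,\qquad J=\big\lfloor\tfrac16\log_2(1/\eps)\big\rfloor .
\]
Then $R_0\ge N^{1/6}\ge\eps^{-1/6}$ and $R_J\asymp\eps^{1/6}\sqrt N$. We will surround $S(0,\eps)$ by random loops at a positive fraction of these $J$ scales.

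\medskip
\textbf{Step 1: a good event for the walk.} First consider the unconditioned walk, started from $1$ and stopped at its hitting time $T$ of $0$. We use three standard bounds. We have $\bP(T=N)\asymp N^{-3/2}$. By Kendall's identity, the time to descend by $h$ takes any given value $t$ with probability $\lesssim\min\{ht^{-3/2},h^{-2}\}$. For $t\ge R^2$, the walk stays in $(0,R)$ up to time $t$ with probability $\lesssim R^{-1}e^{-ct/R^2}$.

Cut the path into \emph{stages}. The initial stage lasts until $X\ge R_0$, and the next has index $0$. A stage of index $j\in[0,J]$ starts in $[R_j,R_j+1)$. It ends when $X$ hits $R_{j-1}$ or enters $[R_{j+1},\infty)$, and the next index is $j-1$ or $j+1$ accordingly. A stage of index $J+1$ ends when $X$ hits $R_J$, and the next index is $J$.

The \emph{cost} of a stage of index $j\le J$ and duration $\tau$ is $1+\tau/R_j^2+H$, where $H$ is the least constant such that
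\[
|X(s)-X(t)|\le H\big(R_j(1+|s-t|)\big)^{1/3}\qquad\text{for all }s,t\text{ in the stage.}
\]
Let $C_j$ be the total cost of the stages of index $j$. We add to $C_0$ the duration of the initial stage divided by $R_0^2$.

Given the past, each cost has a uniformly bounded exponential moment. For $\tau/R_j^2$ this is the usual exit time bound. For $H$ it follows from Bernstein's inequality and a union bound over dyadic time intervals. By optional stopping, the index increases with probability at most $2/5$ from $j\ge1$, and at most $3/5$ from $j=0$. So the number of stages has a bounded exponential moment as well. The walk reaches $R_0$ with probability at most $1/R_0$. With the third standard bound for the initial stage, we obtain $a>0$ such that
\[
\bE\big[e^{a\sum_jC_j};\ X\text{ reaches }R_0\big]\lesssim1/R_0 .
\]
Also, given that it reaches $R_0$, the walk reaches $R_1$ by time $\eps N=\eps^{1/3}R_0^2$ with probability $\lesssim e^{-c\eps^{-1/6}}$.

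Let $E_1$ be the event that $X$ reaches $R_{J+1}$, that $\sum_jC_j\le MJ$, and that $X<R_1$ on $[0,\eps N]$. The last two conditions do not involve the duration of the first stage of index $J+1$. Given all other stages, that duration makes $T=N$ with probability $\lesssim R_J^{-2}$. So, if $M=M(A)$ is large enough,
\[
\bP(E_1^c,\ X\text{ reaches }R_{J+1},\ T=N)\lesssim R_0^{-1}\eps^{A+1}R_J^{-2}\lesssim\eps^AN^{-3/2}.
\]
By the Markov property at time $N/2$, the probability that $T=N$ and $X$ does not reach $R_{J+1}$ is $\lesssim e^{-cN/R_J^2}N^{-3/2}$. Dividing by $\bP(T=N)$, we conclude that $\bP_N(E_1^c)\lesssim\eps^A$. From now on constants may depend on $A$ and $M$.

\medskip
\textbf{Step 2: balanced faces.} Consider a path in the tree of faces. At each interior face, the two edges of the path cut the boundary of the face into two parts, of total length $1$. Call the face \emph{balanced} for the path if both parts have length at least $1/4$. The arguments of the $v_e$ are uniform and independent of each other and of the tree. So the faces along a path are balanced independently, each with probability $1/2$.

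Let $E_2$ be the event that all $|v_e|>2N^{-A-1}$, and that on every path with at least $N^{1/7}$ interior faces, at least a third of them are balanced. A union bound gives $\bP_N(E_2^c)\lesssim N^{-A}\le\eps^A$. We now fix a polynomial in $E_1\cap E_2$.

\medskip
\textbf{Step 3: random loops.} Call $j\in[2,J-2]$ \emph{good} if $\sum_{i\le j+2}4^{i-j}C_i\le100M$. These sums add up to at most $22MJ$, so at least $J/2$ indices are good. Fix a good $j$.

In each excursion of $X$ above $R_{j+1}$ that reaches $R_{j+2}$, mark the first time it does so. Call these times $u_1<\cdots<u_k$. Each ends a stage of index $j+1$, so $1\le k\le C_{j+1}\lesssim1$. Choose an open interval $I\subset(R_j,R_{j+1})$ of length at least $R_j/k$ that contains none of the numbers $\inf_{[u_i,u_{i+1}]}X$.

Let $\mathcal G_i$ be the set of balanced faces $F$ on the path from the root to the face visited at time $u_i$ for which $[b_F,b_F+1]\subset I$. Along this path, $b_F$ increases at each face by the length of the part of $F$ visited after $u_i$. That length is at most $1$, and it is at least $1/4$ if $F$ is balanced. By $E_2$ we have $\#\mathcal G_i\gtrsim R_j$, and the numbers $b_F$, $F\in\mathcal G_i$, are $1/4$-separated. By the choice of $I$, any two of the sets $\mathcal G_i$ are equal or lie on disjoint branches. Discard repetitions and renumber.

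Independently for each $i$, choose $F_i$ uniformly from $\mathcal G_i$. Then choose times $s_i<u_i<t_i$ uniformly from the two parts of $F_i$. Outside the disjoint intervals $[s_i,t_i]$ we have $X<R_{j+2}$. Since $j$ is good, the complementary arcs of the circle have total length $\lesssim R_j^2$. One of them contains $[0,\eps N]$. Moreover, for every arc $U$,
\begin{equation}\label{eq:frost}
\bP(s_i\in U)+\bP(t_i\in U)\lesssim\big(|U|/R_j^2\big)^{1/3}.
\end{equation}
For $|U|<1$ this holds because $s_i$ and $t_i$ have densities $\lesssim1/R_j$. For $|U|\ge1$, note that $X\in I$ only during stages of index $j$ or $j+1$, whose number and costs are bounded. So the values in $I$ taken by $X$ on $U$ are covered by boundedly many intervals of length $\lesssim(R_j|U|)^{1/3}$. Hence $U$ meets $\lesssim(R_j|U|)^{1/3}$ faces of $\mathcal G_i$, which gives \eqref{eq:frost}.

We join these points into a loop $\gamma_j$. Over each complementary arc, go vertically from $t_i$ to height $R_j^2$, then horizontally, and then down to $s_{i+1}$, with indices taken cyclically. Take the image of this path under $\Phi_p$. Inside $F_i$, use the coordinate $p$. Go radially inwards from the point visited at time $s_i$ to a radius uniform in $[N^{-A-1},2N^{-A-1}]$, then along that circle, and then radially out to the point visited at time $t_i$. This path a.s.\ crosses no slit.

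The result is a Jordan curve. The set $S(0,\eps)$ is connected and disjoint from it, and contains points directly below one of its horizontal parts. The region above the horizontal parts is connected to $\infty$. Hence $\gamma_j$ surrounds $S(0,\eps)$.

\medskip
\textbf{Step 4: the length--area argument.} Let $\delta=\diam S(0,\eps)$, let $z$ be the point of $\{|p|=1\}$ visited at time $0$, and define $\rho$ and $\Lambda$ as in Lemma \ref{lem:LA}. If $r$ is the largest distance from $z$ to $\gamma_j$, then $r\ge\delta/2$, and $\gamma_j$ has Euclidean length at least $r$. So its $\rho$-length is at least $r/(r+\delta)\ge1/3$. The good loops therefore have total $\rho$-length at least $J/6$.

Let $\pi_j(Q)$ be the expected number of exterior segments of $\gamma_j$ that meet the box $Q$. Only boxes of size $y\lesssim R_j^2$ are met, and $\pi_j$ has bounded sum over the boxes of each size. By \eqref{eq:frost}, $\pi_j(Q)\lesssim(y/R_j^2)^{1/3}$. Thus, for $j\le j'$,
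\[
\sum_Q\pi_j(Q)\pi_{j'}(Q)\lesssim\sum_{y\lesssim R_j^2,\ y\text{ dyadic}}\big(y/R_{j'}^2\big)^{1/3}\lesssim4^{(j-j')/3}.
\]
By Lemma \ref{lem:LA}, the exterior parts have expected total $\rho$-length $\lesssim(J\Lambda)^{1/2}$.

Given that a face $F$ is crossed, the crossing has bounded density in the coordinate $\log p$, on a region of area $O(\log N)$. Its expected $\rho$-length is therefore $\lesssim(\log N\int_F\rho^2)^{1/2}$. Each face belongs to at most one of the sets $\mathcal G_i$, over all good $j$, and is then chosen with probability $\lesssim1/R_j$. By the Cauchy--Schwarz inequality, the crossings have expected total $\rho$-length $\lesssim(\Lambda\log N\sum_jR_j^{-1})^{1/2}\lesssim\Lambda^{1/2}$.

Altogether $J\lesssim(J\Lambda)^{1/2}$. Thus $\log(2+1/\delta)\gtrsim\log(1/\eps)$ on $E_1\cap E_2$, which proves the proposition. \qed

\begin{thebibliography}{99}
\bibitem{ADH} R.~Abraham, J.-F.~Delmas and P.~Hoscheit. Exit times for an increasing L\'evy tree-valued process. \emph{Probab. Theory Related Fields} 159, 2014.
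\bibitem{Al93} D.~Aldous. The continuum random tree III. \emph{Ann. Probab.} 21, 1993.
\bibitem{Al94} D.~Aldous. Triangulating the circle, at random. \emph{Amer. Math. Monthly} 101, 1994.
\bibitem{Al00} D.~Aldous. Mixing time for a Markov chain on cladograms. \emph{Combin. Probab. Comput.} 9, 2000.
\bibitem{AFST} V.~L.~Alev, D.~Frishberg, M.~Sarantis and P.~Tetali. Faster mixing for triangulations via transport flows. arXiv:2605.02067.
\bibitem{BS} D.~Beliaev and S.~Smirnov. Harmonic measure and SLE. \emph{Comm. Math. Phys.} 290, 2009.
\bibitem{Bi} P.~Biane. Shabat polynomials and harmonic measure. \emph{S\'eminaire de Probabilit\'es XLII}, 2009.
\bibitem{Cai} C.~Cai. The canonical SLE-reversible Weil--Petersson response diffusion. arXiv:2610.00407.
\bibitem{CM} N.~Curien and C.~Marzouk. R\'emy's diffusion on Brownian trees. arXiv:2606.27035.
\bibitem{EPW} S.~N.~Evans, J.~Pitman and A.~Winter. Rayleigh processes, real trees, and root growth with re-grafting. \emph{Probab. Theory Related Fields} 134, 2006.
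\bibitem{EW} S.~N.~Evans and A.~Winter. Subtree prune and regraft: a reversible real tree-valued Markov process. \emph{Ann. Probab.} 34, 2006.
\bibitem{FT} V.~F\'eray and L.~Teyssier. The Aldous chain on cladograms mixes in order $n^2$ steps. arXiv:2609.16955.
\bibitem{FPRW18} N.~Forman, S.~Pal, D.~Rizzolo and M.~Winkel. Aldous diffusion I: a projective system of continuum $k$-tree evolutions. arXiv:1809.07756.
\bibitem{FPRW23} N.~Forman, S.~Pal, D.~Rizzolo and M.~Winkel. The Aldous diffusion: a stationary evolution of the Brownian CRT. arXiv:2305.17269.
\bibitem{FOT} M.~Fukushima, Y.~Oshima and M.~Takeda. \emph{Dirichlet Forms and Symmetric Markov Processes}. Second edition, de Gruyter, 2011.
\bibitem{JSh} J.~Jacod and A.~N.~Shiryaev. \emph{Limit Theorems for Stochastic Processes}. Second edition, Springer, 2003.
\bibitem{JM} P.~W.~Jones and N.~G.~Makarov. Density properties of harmonic measure. \emph{Ann. of Math.} 142, 1995.
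\bibitem{JSm} P.~W.~Jones and S.~K.~Smirnov. Removability theorems for Sobolev functions and quasiconformal maps. \emph{Ark. Mat.} 38, 2000.
\bibitem{LZ} S.~K.~Lando and A.~K.~Zvonkin. \emph{Graphs on Surfaces and Their Applications}. Springer, 2004.
\bibitem{LR} P.~Lin and S.~Rohde. Conformal welding of dendrites. Preprint, 2018. See also P.~Lin, Ph.D. thesis, University of Washington, 2019.
\bibitem{LMW} W.~L\"ohr, L.~Mytnik and A.~Winter. The Aldous chain on cladograms in the diffusion limit. \emph{Ann. Probab.} 48, 2020.
\bibitem{Pom} Ch.~Pommerenke. \emph{Boundary Behaviour of Conformal Maps}. Springer, 1992.
\bibitem{Thu} W.~P.~Thurston, H.~Baik, Y.~Gao, J.~H.~Hubbard, Tan Lei, K.~A.~Lindsey and D.~P.~Thurston. Degree-$d$-invariant laminations. arXiv:1906.05324.
\bibitem{Ver} W.~Vervaat. A relation between Brownian bridge and Brownian excursion. \emph{Ann. Probab.} 7, 1979.
\bibitem{Zyg} A.~Zygmund. On certain lemmas of Marcinkiewicz and Carleson. \emph{J. Approx. Theory} 2, 1969.
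\end{thebibliography}

\end{document}
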